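\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cP}{{\cal P}}
\newcommand{\cU}{{\cal U}}
\newcommand{\cL}{{\cal L}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bfe}{\mathbf{e}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\vt}{\vartheta}
\newcommand{\ep}{\epsilon}
\newcommand{\qed}{\hfill$\square$\par\vspace{1ex}}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}[thm]
\newtheorem{lem}{Lemma}

\title{Scarring on caustics for Laplace eigenfunctions of every smooth strictly convex planar domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Take any planar domain bounded by a smooth curve of positive curvature,
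with Dirichlet, Neumann or Robin boundary conditions.
We prove that a positive proportion of its Laplace eigenfunctions each place a
fixed fraction of their mass on the rays tangent to a single caustic.
Hence no such domain is quantum ergodic, even in position space.
The first $N$ eigenvalues also take at least $cN$ distinct values, and a positive
proportion of the eigenfunctions have sup norm at least $cE^{1/12}$ at eigenvalue $E$.
In every domain sufficiently near a disc, most eigenfunctions are close to
KAM quasimodes.
No parameter is varied and no genericity is assumed.
The main step is arithmetic: we show by the determinant method that almost all
quasi-eigenvalues are polynomially separated from one another.
\end{abstract}

\section{Introduction and main results}
\label{sec:main}

Let $\Omega\subset\R^2$ be a bounded domain whose boundary $\Gamma$ is a
$C^\infty$ closed curve of everywhere positive curvature. We call such a
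domain {\em strictly convex}. Let $\{\phi_j\}$ be any orthonormal basis of
$L^2(\Omega)$ with
\be
 -\Delta\phi_j \;=\; E_j\phi_j, \qquad E_1\le E_2\le\cdots,
\ee
subject to one of the boundary conditions
\be
 \phi_j=0 \quad\mbox{(Dirichlet)}, \qquad
 \gamma\phi_j+\partial_n\phi_j=0 \quad\mbox{(Robin)},
\label{eq:bc}
\ee
where $\gamma\in C^\infty(\Gamma)$ is real and may be zero. Weyl's law reads
\be
 N(R)\;:=\;\#\{j: E_j\le R^2\}\;\sim\;\frac{|\Omega|}{4\pi}R^2 .
\label{eq:weyl}
\ee
A {\em semiclassical measure} of the $\phi_j$ is a measure $\mu$ on the
phase space $\Omega\times S^1$ such that, along a subsequence,
$\langle {\rm Op}_{h_j}(a)\phi_j,\phi_j\rangle\to\int a\,d\mu$ for all
$a\in C_c^\infty(\Omega\times\R^2)$, with $h_j=E_j^{-1/2}$ (see \cite{zworski}).
The basis is {\em quantum ergodic} if a subsequence of density one
converges in this sense to the uniform measure.

Lazutkin \cite{laz73} showed that the billiard in $\Omega$ has a Cantor family
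of {\em caustics}. These are convex curves such that a ray tangent to one of them
remains tangent after reflection. We label a caustic by its rotation
angle $y$, and write $\Lambda_y\subset\Omega\times S^1$ for the set of unit vectors
along its tangent chords. This set is a pair of invariant tori, one for each sense of
circulation, and has zero volume. The whole family fills a fraction $\sigma>0$
of phase space.

Attached to the family are {\em quasimodes} $u_p$, labelled by quantum
numbers $p\in\cP\subset\Z^2$. Each has unit norm, obeys (\ref{eq:bc}),
concentrates on one torus, and satisfies
$\|(\Delta+k_p^2)u_p\|=O(k_p^{-\infty})$ for some wavenumber $k_p$.
Precise definitions are in Section~\ref{sec:proof}.
Let $\Pi_p$ be the orthogonal projection onto the two-dimensional space
$V_p={\rm span}\{u_p,\overline{u_p}\}$. The number
\be
 \omega_j\;:=\;\sup_{p\in\cP}\|\Pi_p\phi_j\|^2\;\in\;[0,1]
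\ee
measures how much of the true eigenfunction $\phi_j$ is accounted for by a
{\em single} quasimode and its time reverse. We prove the following.

\begin{thm}[Modes and quasimodes]
Every strictly convex domain has a family of caustics, filling a fraction
$\sigma>0$ of phase space, such that for every orthonormal eigenbasis
\be
 \liminf_{N\to\infty}\;\frac1N\sum_{j\le N}\omega_j\;\ge\;\sigma .
\label{eq:main}
\ee
\label{thm:main}
\end{thm}

Since each $\Lambda_y$ has zero volume, this rules out equidistribution.

\begin{cor}[Failure of quantum ergodicity]
There is a set $S$ of indices, of lower density at least $\sigma/2$, such that
\begin{enumerate}
\item every semiclassical measure $\mu$ of $\{\phi_j\}_{j\in S}$ has
$\mu(\Lambda_y)\ge\sigma/2$ for some caustic $y$;
\item no weak limit of $\{|\phi_j|^2\}_{j\in S}$ has a bounded density.
\end{enumerate}
In particular no eigenbasis of a strictly convex domain is quantum ergodic.
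\label{cor:qe}
\end{cor}

The proof of Theorem~\ref{thm:main} also gives two statements which make no
reference to phase space.

\begin{cor}[Multiplicities and sup norms]
In every strictly convex domain,
\begin{enumerate}
\item $E_1,\ldots,E_N$ take at least $(\sigma/2-o(1))N$ distinct values;
\item there is $c>0$ such that $\|\phi_j\|_{L^\infty}\ge cE_j^{1/12}$ for a set of
$j$ of positive lower density.
\end{enumerate}
\label{cor:mult}
\end{cor}

For comparison, the $O(R)$ remainder in Weyl's law guarantees only $cN^{1/2}$
distinct values. Both parts fail for the square with its standard basis.

Near the disc, $\sigma$ can be taken close to 1, and we obtain a KAM theorem for
true eigenfunctions.

\begin{thm}[Nearly circular domains]
For each $\ep>0$ there is a $C^\infty$ neighbourhood of the unit circle such that,
for every $\Gamma$ in it, (\ref{eq:main}) holds with $\sigma>1-\ep^3$.
Consequently, outside a set of indices of upper density at most $\ep$, each $\phi_j$
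lies within $L^2$ distance $\ep$ of one of the spaces $V_p$.
\label{thm:disc}
\end{thm}

These results bear on Percival's conjecture \cite{percival} that the
eigenfunctions of a system with mixed dynamics divide into regular ones, living on
invariant tori, and irregular ones. Barnett uses this picture to predict the size of
boundary matrix elements in non-ergodic domains \cite[Section~3.2]{barnett}.
For ergodic billiards the corresponding prediction is the quantum ergodicity
theorem \cite{gl}. The converse question, whether a non-ergodic system can be quantum
ergodic, is discussed by Zelditch in the appendix to \cite{mo}. It has no
general answer, since Gutkin \cite{gutkin} found non-ergodic billiards that are
quantum ergodic.

Quasimodes on invariant tori have long been available, through the work of
Keller--Rubinow \cite{kr}, Lazutkin \cite{lazbook}, Colin de Verdi\`ere \cite{cdv}
and Popov \cite{popov91}. As Arnold stressed \cite{arnold}, they locate eigenvalues
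but need not resemble eigenfunctions, because a quasimode may be spread over many nearly
degenerate levels. A bound on the number of such levels does give scarring
\cite{zelditch}. Hassell \cite{hassell} obtained such a bound for almost every stadium
by varying its length; see \cite{liliu,lizworski} for recent work on bouncing-ball
modes. By varying a parameter, Gomes proved Percival's conjecture for almost every mushroom
billiard \cite{gomes1}, and the failure of quantum ergodicity for almost every member of
a generic family of KAM Hamiltonians \cite{gomes2}.

The closest result to ours is that of Gomes--Hassell \cite{gh}, who found positive mass
on individual tori for almost every member of a family of KAM Hamiltonians on a
surface. They use the parameter to separate the quasi-eigenvalues, and then apply
Weyl's law and the pigeonhole principle. We borrow this last step. The results just
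cited for mixed and KAM systems discard an unknown null set of parameters, and so decide
nothing about a given system. To our knowledge Corollary~\ref{cor:qe} is new even
for almost every strictly convex domain.

Our contribution is to separate the quasi-eigenvalues of a {\em fixed} domain.
There are about $R^2$ of them below $R$, so we need the number of
near-coincidences $k_p\approx k_{p'}$, $p\neq p'$, to be $o(R^2)$. Curvature of the level
sets of $p\mapsto k_p$ is not enough: for the square there are about $R^2\log R$
exact coincidences. What helps is that near the boundary of any strictly convex domain
$k_{(m,q)}\approx c_1m+c_2m^{1/3}q^{2/3}$. For fixed $m$, a coincidence is then a
lattice point extremely close to a small smooth perturbation of the surface
\be
 z\;=\;x_1^{2/3}-x_2^{2/3}.
\label{eq:model}
\ee
This surface has degree nine, and contains no line or parabola apart from the line of
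trivial coincidences. We show that these two facts survive the perturbation in a
form strong enough for the determinant method of Bombieri--Pila \cite{bp}, as
developed for surfaces by Heath-Brown \cite{hb02,hb09}. The resulting bound is
$O(R^{23/12+\ep})$.

Section~\ref{sec:proof} proves the two theorems from a lemma on quasimodes and a lemma
on lattice points. The lattice point lemma is proved in Section~\ref{sec:lattice}.
Section~\ref{sec:semi} deduces the corollaries and says what is left open.
The Appendix constructs the quasimodes in the form we need, normalizing them with
the boundary identity of \cite{barnett}.

\section{Proof of Theorems~\ref{thm:main} and \ref{thm:disc}}
\label{sec:proof}

\subsection{Families of caustics}

A ray leaving $\Gamma$ is described by the anticlockwise arclength $s$ of its base
point and its angle $\vt\in(0,\pi)$ to the tangent. Let $\T=\R/2\pi\Z$, let
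$J\subset(0,\pi)$ be a compact interval, and let $(t,y)\mapsto(s,\vt)$ be a smooth
embedding of $\T\times J$ in $\Gamma\times(0,\pi/2)$. Write $\bX(t,y)\in\Gamma$ for the
base point and $\bfe(t,y)=(\cos\theta,\sin\theta)$ for the direction of the ray.
We often suppress $y$, and a subscript $t$ or $y$ on these functions denotes a
derivative. Put
\be
 w=|\bX_t|\sin\vt, \qquad \bc=\bX+\frac{w}{\theta_t}\,\bfe ,
\ee
and define smooth functions on $J$ by
\be
 I=\frac1{2\pi}\int_\T\bfe\cdot\bX_t\,dt,\qquad
 \ell=\frac1{2\pi}\int_\T|\bX(t+y)-\bX(t)|\,dt,\qquad
 L=\frac{\ell-yI}{2\pi}.
\label{eq:IL}
\ee
A {\em family of caustics} is such an embedding together with a compact set $\cC$
in the interior of $J$, of positive measure and without isolated points, such that
the following hold.
\begin{itemize}
\item[(F1)] For $y\in\cC$ the billiard map is $(t,y)\mapsto(t+y,y)$, and
$|e^{ily}-1|\ge c_0l^{-2}$ for all integers $l\ne0$, with $c_0>0$ fixed.
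\item[(F2)] For $y\in J$ the maps $t\mapsto s$ and $t\mapsto\theta$ are increasing
circle diffeomorphisms, and $\bc_t\cdot\bfe>0$. At fixed $s$ we have $\partial_y\vt>0$.
\item[(F3)] $L>0$ and $L'>0$ on $J$.
\end{itemize}
With $\bfe^\perp=(-\sin\theta,\cos\theta)$ we have $\bX_t\cdot\bfe^\perp=-w$, so
$\bc_t$ is parallel to $\bfe$. By (F2), $\bc$ traces a strictly convex curve, the caustic,
whose tangents are the rays. For $y\in\cC$ we set
\[
 \Lambda_y^\pm=\{(\bX(t)+\tau\bfe(t),\,\pm\bfe(t)):\;t\in\T,\;0<\tau<|\bX(t+y)-\bX(t)|\},
\]
and $\Lambda_y=\Lambda_y^+\cup\Lambda_y^-$. The two halves are disjoint.

Since $2\pi I=\oint\cos\vt\,ds$, we have $I>0$ and $I'<0$, and therefore $(L/I)'>0$.
Whenever the billiard map is $t\mapsto t+y$ on the curve labelled $y$, the law of
reflection says that $\bfe(t-y)-\bfe(t)$ is normal to $\Gamma$ at $\bX(t)$. It is thus
orthogonal to $\bX_t$ and $\bX_y$, and differentiating (\ref{eq:IL}) gives, at such $y$,
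\be
 \ell'=I,\qquad 2\pi L'=-yI',\qquad IL'-LI'=\frac{\ell\,|I'|}{2\pi}.
\label{eq:dL}
\ee
The invariant area form $\sin\vt\,ds\,d\vt$ has a density in $(t,y)$ which, for $y\in\cC$, is
unchanged by $t\mapsto t+y$. This density is therefore constant in $t$, and equals $|I'|$.
The fraction of phase space filled by the tori is then
\be
 \sigma\;=\;\frac{2}{|\Omega|}\int_\cC\ell\,|I'|\,dy .
\label{eq:sigma}
\ee

We use two standard forms of the KAM theorem.
\begin{itemize}
\item[(K1)] For any strictly convex $\Omega$ there is a $C^\infty$ diffeomorphism
$(t,y)\mapsto(s,\vt)$ from $\T\times[0,y_0)$ onto a neighbourhood of $\{\vt=0\}$ in
$\Gamma\times[0,\pi)$, with $s_t>0$, such that the billiard map is $(t,y)\mapsto(t+y,y)$
for all $y$ in a set of Lebesgue density one at $0$. This is Lazutkin's theorem
\cite{laz73}, with smoothness up to the boundary as in
Kovachev--Popov \cite{kp}; see also \cite{popov94}. (These references use
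action-angle variables. Our $y$ is a smooth function of the square root of the action
measured from the boundary.)
\item[(K2)] Fix $J$ and $c_0$. If $\Gamma$ is close enough to the unit circle in $C^\infty$,
there is a smooth embedding of $\T\times J$ for which the billiard map is
$(t,y)\mapsto(t+y,y)$ at every $y\in J$ obeying the inequality in (F1). As $\Gamma$ tends
to the circle, the embedding tends in $C^\infty$ to $(s,\vt)=(t,y/2)$. This is the
Whitney-smooth twist theorem \cite{poschel,lazbook}.
\end{itemize}

In case (K1) take $J=[\delta,4\delta]$ with $\delta$ small. Almost every $y$ obeys the
inequality in (F1) for some $c_0$, so we can choose $\cC\subset[2\delta,3\delta]$.
The conditions (F2) hold at $y=0$, and hence for small $y$. The functions (\ref{eq:IL})
are smooth up to $y=0$, with $L(0)=0$, and (\ref{eq:dL}) holds on a set accumulating at $0$.
Hence
\be
 I=I_0-I_2y^2+O(y^3),\qquad L=L_3y^3+O(y^4),
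\label{eq:cusp}
\ee
with $I_0,I_2>0$ and $L_3=I_2/3\pi$. This gives (F3).

In case (K2) the conditions (F2) and (F3) are inherited from the disc, for which
\be
 I=\cos\vt,\qquad \ell=2\sin\vt,\qquad \pi L=\sin\vt-\vt\cos\vt,\qquad \vt=y/2 .
\label{eq:disc}
\ee
For the disc, (\ref{eq:sigma}) with $\cC$ replaced by $(0,\pi)$ equals 1. We can therefore fix
$J$, $c_0$ and $\cC$ so that $\sigma>1-\ep^3$ for all $\Gamma$ near the circle.

\subsection{Quasimodes}

Let $q_0=3/4$ in the Dirichlet case and $q_0=1/4$ in the Robin case. The next lemma is
essentially known \cite{lazbook,popov91}. We prove it in the Appendix because we rely on
the smooth dependence of $k_p$ on $p$.

\begin{lem}
For any family of caustics there is a real function $\beta(y,k)=O(1/k)$, smooth in
$(y,1/k)\in J\times[0,1]$, with the following property. Put
$L_k(y)=L(y)-(q_0+\beta(y,k))/k$. Let $\cP$ be the set of $p=(m,q)\in\Z^2$, with $m$
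sufficiently large, for which
\be
 kI(y)=m,\qquad kL_k(y)=q
\label{eq:ebk}
\ee
has a solution $(k_p,y_p)$ with ${\rm dist}(y_p,\cC)\le k_p^{-1/2}$. Then for $p\in\cP$ there is
$u_p\in C^\infty(\overline\Omega)$ of unit $L^2$ norm, obeying (\ref{eq:bc}), such that
\begin{enumerate}
\item[(a)] $\|(\Delta+k_p^2)u_p\|=O(k_p^{-\infty})$;
\item[(b)] if $k_p\to\infty$ and $y_p\to y$, the semiclassical measure of $u_p$ (with
$h=1/k_p$) is a probability measure carried by $\Lambda_y^+$;
\item[(c)] $\|u_p\|_{L^\infty}\ge ck_p^{1/6}$.
\end{enumerate}
\label{lem:quasi}
\end{lem}

The solution of (\ref{eq:ebk}) is unique for large $m$, because $(L/I)'>0$.
The measure of $\overline{u_p}$ is carried by $\Lambda_y^-$, so
$\langle u_p,\overline{u_p}\rangle\to0$.

To count the quasimodes, consider the set of points $(kI(y),kL(y))$ with $0<k\le R$ and $y\in\cC$.
By (\ref{eq:dL}) and (\ref{eq:sigma}) its area is $\sigma|\Omega|R^2/8\pi$. When $k$ is large,
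any integer point within distance 1 of $(kI(y),kL(y))$ belongs to $\cP$, with $k_p=k+O(1)$ and
$y_p=y+O(1/k)$. The unit squares centred at these integer points cover all but a bounded part of
the set. Hence
\be
 \#\{p\in\cP:k_p\le R\}\;\ge\;(\sigma/2-o(1))\,N(R).
\label{eq:count}
\ee

\subsection{Separation of the quasi-eigenvalues}

The arithmetic input is the following lemma, proved in Section~\ref{sec:lattice}.
We write $x=(x_1,x_2)$, call $\{x_1=x_2\}$ the diagonal, and give $C^\infty(U)$ the topology of
locally uniform convergence of all derivatives.

\begin{lem}
Let $U\subset\R^2$ be open and connected, let $K\subset U$ be compact, and let
$g_0=(x_2-x_1)G_0$ with $G_0$ real analytic on $U$. Assume that
\begin{itemize}
\item[(H1)] no nonzero polynomial $P(x,z)$ of degree at most 8 in $z$ vanishes on the
graph $z=g_0(x)$;
\item[(H2)] for no nonconstant polynomial curve $x(t)$ of degree at most 2, with $x(0)\in K$,
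is the germ of $G_0(x(t))$ at $t=0$ a rational function.
\end{itemize}
Then there are $B>1$ and an open neighbourhood $\cU$ of $g_0$ in $C^\infty(U)$ with the following
property. Let $g_m$ be smooth functions vanishing on the diagonal and converging, as
$m\to\infty$, to some $g\in\cU$. Let $\cL=\alpha\Z\times\alpha\Z\times\alpha'\Z$ with
$\alpha,\alpha'>0$. Then, for each $\ep>0$, the number of points $(x,z)\in m^{-1}\cL$ with
\be
 x\in K,\qquad x_1\neq x_2,\qquad |z-g_m(x)|\le m^{-B}
\label{eq:near}
\ee
is $O(m^{11/12+\ep})$.
\label{lem:lattice}
\end{lem}

The implied constant may depend on the sequence $g_m$, on $\cL$ and on $\ep$, but $B$ and $\cU$
do not. We now apply this to (\ref{eq:ebk}). Given $B$, call $p\in\cP$ {\em isolated} if
$|k_p-k_{p'}|>k_p^{-B-1}$ for all other $p'\in\cP$.

\begin{lem}
Take the family (K1) with $\delta$ sufficiently small, or the family (K2) with $\Gamma$ sufficiently
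close to the circle. Then there is $B$ such that, for each $\ep>0$, all but $O(R^{23/12+\ep})$ of
the $p\in\cP$ with $k_p\le R$ are isolated.
\label{lem:sep}
\end{lem}

{\bf Proof.}
Fix a large integer $m$. For $y,y'\in J$ put $k=m/I(y)$ and
\be
 x_1=\frac{L_k(y)}{I(y)},\qquad x_2=\frac{L_k(y')}{I(y)},\qquad z=\frac{I(y')}{I(y)}-1 .
\label{eq:surf}
\ee
Since $(L/I)'>0$ and $L'>0$, the map $(y,y')\mapsto x$ is a diffeomorphism onto its image.
So (\ref{eq:surf}) is the graph of a function $z=g_m(x)$, which vanishes on the diagonal.
As $m\to\infty$, $g_m$ converges in $C^\infty$ to the function $g$ obtained by replacing $L_k$ by $L$.

Suppose that $p=(m,q)$ and $p'=(m',q')$ are distinct, and that $|k_p-k_{p'}|\le k_p^{-B-1}$. Set
$y=y_p$ and $y'=y_{p'}$ in (\ref{eq:surf}). By (\ref{eq:ebk}) the resulting point of the graph
is within $O(m^{-B-2})$ of
\be
 m^{-1}(q,\;q',\;m'-m).
\label{eq:pt}
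\ee
Moreover $q\neq q'$, since otherwise the vanishing of $g_m$ on the diagonal would force $m'=m$.
If Lemma~\ref{lem:lattice} applies, after a fixed rescaling of the coordinates, then there are
$O(m^{11/12+\ep})$ points (\ref{eq:pt}) for each $m$. Summing over $m=O(R)$ gives the result.
It remains to exhibit $g_0$ in the two cases.

{\em Case (K1).} Put $y=\delta a$ and $y'=\delta b$. Multiply $x$ by $\alpha=I_0/(L_3\delta^3)$ and
$z$ by $\alpha'=I_0/(I_2\delta^2)$. By (\ref{eq:cusp}), as $\delta\to0$ the parametrization of the
rescaled graph of $g$ tends in $C^\infty([1,4]^2)$ to $(a^3,b^3,a^2-b^2)$. So the rescaled $g$
tends to the function $g_0$ of (\ref{eq:model}) on $U=(2,60)^2$. For small $\delta$ and large $m$
the rescaled points (\ref{eq:pt}) lie over $K=[7,28]^2$. Once (H1) and (H2) are checked, we
fix $\delta$ so small that the rescaled $g$ lies in $\cU$.

Analytic continuation around the axes produces nine distinct branches of $g_0$, and this gives
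(H1). For (H2), suppose that $G_0(x(t))$ is rational, and write $x_1=a^3$, $x_2=b^3$ along the
curve. If $x_1\equiv x_2$ then $G_0=-2/(3a)$, so $a=b$ is rational. Otherwise $z=a^2-b^2$ is a nonzero
rational function, and the identities
\[
 z^3=x_1^2-x_2^2-3a^2b^2z,\qquad x_1^2+x_2^2=(a^2+b^2)(z^2+a^2b^2)
\]
show in turn that $a^2b^2$ and $a^2+b^2$ are rational. Then so are $a^2$, $b^2$, $a=x_1/a^2$ and
$b=x_2/b^2$. A polynomial of degree at most 2 which is the cube of a rational function is
constant. So $x(t)$ is constant, which proves (H2).

{\em Case (K2).} Take $\alpha=\alpha'=1$, and let $g_0$ be the function $g$ of the disc.
Choose $U$ and $K$ compactly contained in the interior of the image of $J\times J$, with the image of
$\cC\times\cC$ interior to $K$. Then $g\to g_0$ as $\Gamma$ tends to the circle.
By (\ref{eq:disc}) the graph of $g_0$ is
\be
 \pi x_1=\tan\vt-\vt,\qquad \frac{\pi x_2}{1+z}=\tan\vt'-\vt',\qquad 1+z=\frac{\cos\vt'}{\cos\vt},
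\label{eq:discsurf}
\ee
with $\vt,\vt'\in(0,\pi/2)$. A nonzero polynomial vanishing on it would give, for a generic fixed
$x_1$, an algebraic relation between $\vt'$ and $e^{i\vt'}$. Hence (H1) holds.

For (H2) we use Ax's theorem \cite{ax}: if $f_1,\ldots,f_r\in t\,\C[[t]]$ are linearly independent
over $\mathbb{Q}$, then the field generated by the $f_i$ and $e^{f_i}$ has transcendence degree at
least $r+1$ over $\C$. Suppose that $x(t)$ is nonconstant and $G_0(x(t))$ is rational, so that the
three expressions (\ref{eq:discsurf}) are rational in $t$. If one of $e^{i\vt},e^{i\vt'}$ were algebraic over
$\C(t)$, then by (\ref{eq:discsurf}) so would be the other, and so would $\vt$ and $\vt'$. The case $r=1$
would make both angles constant, and hence $x(t)$ constant. So both exponentials are
transcendental over $\C(t)$.

By (\ref{eq:discsurf}), all of $\vt,\vt',e^{i\vt'}$ are algebraic over $\C(t,e^{i\vt})$. The case $r=2$
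gives $\vt'=\lambda\vt+{\rm const}$ with $\lambda\in\mathbb{Q}$. Now $\cos\vt'/\cos\vt$ is an
algebraic function of $e^{i\vt}$ which lies in $\C(t)$, so it is constant. This forces
$\vt'\in\pm\vt+\pi\Z$, and so $\vt'=\vt$. But on the diagonal $G_0=I'/L'=-\pi/\vt$. Thus $\vt$ and
$\tan\vt$ are rational in $t$, contradicting the transcendence of $e^{i\vt}$.
\qed

\subsection{From quasimodes to eigenfunctions}
\label{sec:windows}

To each isolated $p$ attach the window of levels
\[
 {\cal W}_p=\{j:\;|E_j-k_p^2|\le k_p^{-B-1}\}.
\]
For large $k_p$ these windows are disjoint. By Lemma~\ref{lem:quasi}(a), the expansion of $u_p$ in
the $\phi_j$ with $j\notin{\cal W}_p$ has norm $O(k_p^{-\infty})$. The same is true of $\overline{u_p}$, since
the boundary condition is real. As $u_p,\overline{u_p}$ is an asymptotically orthonormal basis of $V_p$,
\be
 \sum_{j\in{\cal W}_p}\omega_j\;\ge\;\sum_{j\in{\cal W}_p}\|\Pi_p\phi_j\|^2\;=\;2-o(1).
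\label{eq:two}
\ee
By (\ref{eq:count}) and Lemma~\ref{lem:sep}, there are at least $(\sigma/2-o(1))N(R)$ isolated $p$
with $k_p\le R$. Their windows lie among the first $N(R+1)$ levels. Summing (\ref{eq:two}) and using
(\ref{eq:weyl}) gives (\ref{eq:main}).

The family (K1) now gives Theorem~\ref{thm:main}. For the family (K2), the mean of $1-\omega_j$ is
asymptotically below $\ep^3$. So the set where $1-\omega_j\ge\ep^2$ has upper density at most $\ep$.
Since $1-\omega_j=\inf_p{\rm dist}(\phi_j,V_p)^2$, this proves Theorem~\ref{thm:disc}.
\qed

\section{Lattice points near a surface}
\label{sec:lattice}

Here we prove Lemma~\ref{lem:lattice}. We cut the graph into small patches, show that the lattice
points of each patch lie on an algebraic curve of bounded degree, and count them on each component of
that curve. The limit $g$ is merely smooth, and is not equal to $g_0$. We therefore begin by turning
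(H1) and (H2) into inequalities which are stable under perturbation.

\subsection{Two uniform bounds}

Let ${\cal M}$ be the set of monomials $x_1^ix_2^jz^l$ with $i+j\le D$ and $l\le8$. There are
$s=9(D+1)(D+2)/2$ of them, and their degrees sum to $d_1=3D^3+O(D^2)$. The degrees of the $s$ lowest
monomials in two variables sum to $d_2=9D^3+O(D^2)$. We fix $D$ so large that
\be
 \tfrac{7}{20}\,d_2\;>\;d_1 .
\label{eq:D}
\ee

Call a curve $\eta(t)=(x(t),z(t))=\eta_0+\eta_1t+\eta_2t^2$ in $\R^3$ {\em normalized} for a function $g$ if
\[
 x(0)\in K,\qquad |z(0)-g(x(0))|\le1,\qquad |\eta_1|^2+|\eta_2|=1 .
\]
Let $[\eta]$ be the largest absolute value of a coefficient of the two polynomials $x_2(t)-x_1(t)$ and $z(t)$.
It measures how far $\eta$ is from lying in the line $\{x_1=x_2,\,z=0\}$.

We claim that there are $n_0\ge1$, $c>0$ and an open neighbourhood $\cU$ of $g_0$ such that every $g\in\cU$
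vanishing on the diagonal has the following two properties.
\begin{itemize}
\item[(A)] If $P$ is a real combination of ${\cal M}$ with unit coefficient vector, then at each point of $K$ some
derivative of $P(x,g(x))$ of order between 0 and $n_0$ has size at least $c$.
\item[(B)] If $\eta$ is normalized, then at $t=0$ some derivative of $\psi(t)=z(t)-g(x(t))$ of order between 0 and
$n_0$ has size at least $c[\eta]$.
\end{itemize}

If (A) failed for all choices of $n_0,c,\cU$, compactness would give a nonzero $P$ for which $P(x,g_0(x))$ vanishes
to infinite order at a point. By analyticity this contradicts (H1).

If (B) failed for all choices, there would be functions $g^\nu=(x_2-x_1)G^\nu$ tending to $g_0$, and normalized curves
$\eta^\nu$, such that all derivatives of $\psi^\nu$ at $0$ up to order $\nu$ are smaller than $[\eta^\nu]/\nu$. Here
$G^\nu\to G_0$ in $C^\infty(U)$. Pass to a subsequence along which $\eta^\nu$ converges to $\eta=(x,z)$, and
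$(x^\nu_2-x^\nu_1,\,z^\nu)/[\eta^\nu]$ converges to a pair of polynomials $(\tilde d,\tilde z)\neq(0,0)$.
Comparing Taylor series gives
\[
 z(t)=g_0(x(t)),\qquad \tilde z(t)=\tilde d(t)\,G_0(x(t)).
\]
Since $\eta$ is nonconstant, the first identity shows that $x(t)$ is nonconstant. The second shows that
$\tilde d\ne0$ and that $G_0(x(t))$ is rational. This contradicts (H2), and the claim follows.

Now fix $D_1\ge n_0$ so large that $s_1=(D_1+1)(D_1+2)/2$ is at least $12n_0D_1$, and put
$B=\max(d_2,\,6D_1,\,n_0+2)$. Let $m$ be large, so that $g_m\in\cU$, and let
\[
 \rho=m^{-7/20}.
\]
Cover $K$ by $O(\rho^{-2})$ discs of radius $\rho$ centred in $K$. Let $Z$ be the set of points (\ref{eq:near}) lying over
one such disc. Since $\frac7{10}+\frac{13}{60}=\frac{11}{12}$, it suffices to prove, uniformly in the disc, that
\be
 \#Z=O(m^{13/60+\ep}).
\label{eq:patch}
\ee
All derivatives of $g_m$ are bounded near $K$ uniformly in $m$.

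\subsection{The points of a patch lie on a curve}

Evaluate the $s$ monomials of ${\cal M}$ at any $s$ points of $Z$, and take the determinant. It is an integer multiple of
$c_1m^{-d_1}$, where $c_1>0$ depends only on $\cL$. Replacing $z$ by $g_m(x)$ changes it by $O(m^{-B})$. The rows are then
values of smooth functions of $x$, which we expand in Taylor series about the centre of the disc. A term in the
multilinear expansion vanishes unless the rows use distinct monomials, so the determinant is $O(\rho^{d_2})$. By (\ref{eq:D})
it is zero for large $m$.

Hence some real combination $P$ of ${\cal M}$, with unit coefficient vector, vanishes on $Z$. The function
\[
 f(x)=P(x,g_m(x))
\]
is $O(m^{-B})$ at the points of $Z$, and by (A) its $n_0$-jet at the centre is bounded away from zero.

We use $f$ to make a second determinant vanish. Put $M=6D_1-1$, and let $T_M$ be the space of polynomials in $x$ of degree at
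most $M$, expanded about the centre. Consider the map $T_{M-n_0}\to T_M$ which sends $A$ to the Taylor polynomial of $Af$. It is
injective, because $f$ vanishes to order at most $n_0$. It is uniformly bounded below, because the $M$-jet of $f$ stays in a compact
set of jets with this property. Let $Y$ be the orthogonal complement of its range, so that
\[
 \dim Y\le n_0(M+1)\le s_1/2 .
\]
Any function of $x$ with bounded derivatives can be written on the disc as $v+Af+O(\rho^{M+1})$, with $v\in Y$ and $A$ bounded.
On $Z$ it therefore agrees with an element of $Y$ up to $O(\rho^{6D_1})$.

Choose any two of the coordinates $x_1,x_2,z$, and evaluate the $s_1$ monomials of degree at most $D_1$ in these two coordinates at any
$s_1$ points of $Z$. The resulting matrix is bounded, and lies within $O(\rho^{6D_1})$ of a matrix of rank at most $s_1/2$. Its
determinant is therefore
\[
 O(\rho^{3D_1s_1})=o(m^{-D_1s_1}),
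\]
and by integrality it is zero.

Thus there are nonzero polynomials $Q_1(x_1,x_2)$, $Q_2(x_1,z)$ and $Q_3(x_2,z)$, of degree at most $D_1$, all vanishing on $Z$.
On each irreducible component of their common zero set in $\C^3$, every two coordinates are algebraically dependent. So each component
is a point or a curve. By B\'ezout's theorem the number of components and their degrees are bounded independently of $m$.

\subsection{Counting on each curve}

After the linear map taking $m^{-1}\cL$ to $\Z^3$, the set $Z$ lies in a cube of side $H=O(m\rho)=O(m^{13/20})$.

{\em Degree at least three.} An irreducible affine curve of degree $d$ has $O_{d,\ep}(H^{1/d+\ep})$ integer points in a cube of side $H$,
uniformly in its coefficients. This is the theorem of Bombieri--Pila \cite{bp}, extended to space curves by Pila \cite{pila}.
For $d\ge3$ it gives (\ref{eq:patch}).

{\em Ellipses and hyperbolas.} An irreducible curve of degree two is a plane conic. If it contains five points of $Z$, its plane is
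rational. A coordinate projection which is injective on that plane maps it to a conic with integer coefficients of size $m^{O(1)}$.
Unless this conic is a parabola, completing squares turns its equation into $a\xi^2+b\zeta^2=c$. Here $a,b,c$ are nonzero integers,
and they and the integer unknowns $\xi,\zeta$ have size $m^{O(1)}$. Such an equation has $O(m^\ep)$ solutions
\cite[Lemma~3.5]{vw}.

{\em Lines and parabolas.} We may assume the curve is real, since otherwise it has $O(1)$ real points. Return to the original
coordinates, and cut each parabola in two at its vertex. We show that a line or half-parabola contains at most $n_0$ points of $Z$.

Suppose it contains $n_0+1$. Parametrize it by a normalized curve $\eta(t)$, starting at the first of these points and, for a
half-parabola, moving away from the vertex. Then the points have parameters $t\ge0$, and $\eta_1\cdot\eta_2\ge0$, so that
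\[
 |\eta(t)-\eta(0)|^2\ge|\eta_1|^2t^2+|\eta_2|^2t^4 .
\]
The parameters therefore lie in an interval $[0,C\rho^{1/2}]$. They are separated by at least a constant times $1/m$, since $\eta'$ is
bounded there. Since $\eta(0)$ is off the diagonal, $[\eta]\ge\alpha/m$.

Write $g_m=(x_2-x_1)G_m$. The function
\[
 \frac{\psi(t)}{[\eta]}=\frac{z(t)-(x_2(t)-x_1(t))\,G_m(x(t))}{[\eta]}
\]
has uniformly bounded derivatives on the interval, and is $O(m^{1-B})$ at the $n_0+1$ parameters. Its divided differences of
order $r\le n_0$ are $O(m^{1+r-B})=O(1/m)$. By the mean value theorem its $r$th derivative is $O(1/m)$ somewhere in the interval,
and hence $O(\rho^{1/2})$ at $t=0$. For large $m$ this contradicts (B).

This proves (\ref{eq:patch}), and with it Lemma~\ref{lem:lattice}.
\qed

\section{Semiclassical consequences}
\label{sec:semi}

\subsection{Concentration on caustics}

{\bf Proof of Corollary~\ref{cor:qe}.}
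Let $S=\{j:\omega_j>\sigma/2\}$. Since $\omega_j\le1$, (\ref{eq:main}) shows that $S$ has lower density at least $\sigma/2$.
For $j\in S$ choose $p=p(j)$ and a unit vector $v_j\in V_p$ with $|\langle\phi_j,v_j\rangle|^2>\sigma/2$. The $\phi_j$ tend weakly to
zero, so $k_p\to\infty$. Pairing $(\Delta+k_p^2)v_j$ with $\phi_j$ gives $E_j-k_p^2=O(k_p^{-\infty})$, so the two semiclassical
scales agree.

Let $\mu$ be a semiclassical measure along $S$. After passing to a further subsequence, $y_p\to y\in\cC$ and the $v_j$ have a
semiclassical measure $\mu'$. By Lemma~\ref{lem:quasi}(b) and the disjointness of $\Lambda_y^\pm$, $\mu'$ is a probability measure
carried by $\Lambda_y$. For a compactly supported symbol $0\le a\le1$, split $v_j$ into ${\rm Op}(a)v_j$ and the remainder.
The Cauchy--Schwarz inequality gives, in the limit,
\[
 (\sigma/2)^{1/2}\;\le\;\Big(\int a^2\,d\mu\Big)^{1/2}+\Big(\int(1-a)^2\,d\mu'\Big)^{1/2}.
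\]
Letting $a$ tend pointwise to the indicator function of $\Lambda_y$ proves part 1.

Inside $\Omega$ the measure $\mu$ is invariant under straight-line motion \cite[Chapter~5]{zworski}. On each of $\Lambda_y^\pm$ it is
therefore the product of $d\tau$ with a measure in $t$. Each chord touches the caustic at the interior point $\tau=w/\theta_t$ (see the
Appendix). So for small $\ep$ the part of $\Lambda_y$ with $|\tau-w/\theta_t|\le\ep$ has $\mu$-measure at least $c\ep$. The map
$(t,\tau)\mapsto\bX+\tau\bfe$ has Jacobian $|w-\tau\theta_t|$, so this part projects onto a set of area $O(\ep^2)$. Hence the
projection of $\mu$, which is the weak limit of $|\phi_j|^2$ in $\Omega$, has no bounded density. This proves part 2.

Finally, a set of density one has infinitely many indices in common with $S$, so the basis is not quantum ergodic.
\qed

\subsection{Multiplicities and sup norms}

{\bf Proof of Corollary~\ref{cor:mult}.}
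Among the first $N$ levels, Section~\ref{sec:windows} provides at least $(\sigma/2-o(1))N$ windows. They are nonempty by (\ref{eq:two}),
and occupy disjoint energy intervals. This is part 1.

At most $\sigma N/4$ of these windows contain more than $4/\sigma$ levels. Take one of the others, and put
\[
 f=u_p-\sum_{j\in{\cal W}_p}\langle u_p,\phi_j\rangle\phi_j .
\]
Both $f$ and $\Delta f$ are $O(k_p^{-\infty})$ in $L^2$, and $f$ obeys (\ref{eq:bc}). By elliptic regularity and the embedding
$H^2\subset L^\infty$, $f$ is uniformly $O(k_p^{-\infty})$. Lemma~\ref{lem:quasi}(c) then shows that one of the at most $4/\sigma$
eigenfunctions in the sum has sup norm at least $ck_p^{1/6}$. This is part 2, with lower density at least $\sigma/4$.
\qed

\subsection{What remains open}

We have not proved Percival's conjecture. Its regular half would assert that $\omega_j\to1$ along a set of density $\sigma$.
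Our argument separates the quasi-eigenvalues from each other. It does not exclude that they coincide, to all orders, with levels
belonging to the rest of phase space. Weyl's law limits the number of such levels, and this is why we obtain a fixed fraction of the mass
in general and nearly all of it near the disc. Nor do we say anything about the irregular eigenfunctions.

\section*{Appendix A: Construction of the quasimodes}

We prove Lemma~\ref{lem:quasi} by superposing plane waves. The Helmholtz equation then holds exactly, and the construction can be
carried out on the boundary. Put
\[
 W(t)=\int_0^t\bfe\cdot\bX_t\,dt,\qquad \Phi(\br,t)=(\br-\bX(t))\cdot\bfe(t)+W(t),
\]
and, for a smooth amplitude $b(t,y,k)$ to be chosen,
\be
 u(\br)=\Big(\frac{k}{2\pi}\Big)^{1/2}\int_\T e^{ik\Phi(\br,t)}\,\theta_t^{1/2}\,b\;dt .
\label{eq:u}
\ee
The integrand is periodic when $kI(y)\in\Z$, which we assume. Clearly $(\Delta+k^2)u=0$.

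\vspace{1ex}
{\em Stationary points.}
We have $\Phi_t=\theta_t\,(\br-\bX)\cdot\bfe^\perp$, so $t$ is stationary exactly when $\br=\bX(t)+\tau\bfe(t)$ for some $\tau$. There
\be
 \Phi_{tt}=\theta_t\,(w-\tau\theta_t).
\label{eq:hess}
\ee
Let $y\in\cC$ and $\br=\bX(t)$. The stationary points are $t$ (the outgoing ray) and $t-y$ (the incoming ray). The second derivatives at
these points are $\theta_t(t)w(t)$ and $-\theta_t(t-y)w(t)$; the latter follows by differentiating $\Phi_t(\bX(t+y),t)=0$.
Thus (\ref{eq:hess}) changes sign along each chord, and the caustic lies inside $\Omega$.

The two critical values are $W(t)$ and $W(t-y)+|\bX(t)-\bX(t-y)|$. By the law of reflection their difference has zero $t$-derivative.
It therefore equals its mean, and by (\ref{eq:IL}) the second critical value is $W(t)+2\pi L$.

For $y$ near $\cC$ the two nondegenerate stationary points persist and depend smoothly on $(t,y)$. A smooth function which vanishes for
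$y\in\cC$ vanishes there to infinite order, as $\cC$ has no isolated points. So all the identities just found hold up to $O(k^{-\infty})$
when ${\rm dist}(y,\cC)\le k^{-1/2}$, which we assume from now on.

Write $F=w^{-1/2}e^{ikW+i\pi/4}$ and $\zeta=e^{2\pi ikL-i\pi/2}$. Stationary phase gives, at $\bX(t)$,
\be
\begin{split}
 u&=F\,\big[b(t)+\zeta b(t-y)+O(1/k)\big],\\
 \partial_nu&=-ik\sin\vt\;F\,\big[b(t)-\zeta b(t-y)+O(1/k)\big].
\end{split}
\label{eq:lead}
\ee
Let ${\cal B}u=u$ in the Dirichlet case, and ${\cal B}u=(\partial_nu+\gamma u)/(-ik\sin\vt)$ in the Robin case. With the upper sign for
Dirichlet, the full expansion has the form
\be
 {\cal B}u\sim F\,\big[B_+b\pm\zeta B_-b\big],
\label{eq:full}
\ee
where
\[
 B_+b=b(t)+\sum_{\nu\ge1}k^{-\nu}(D_\nu^+b)(t),\qquad B_-b=b(t-y)+\sum_{\nu\ge1}k^{-\nu}(D_\nu^-b)(t-y).
\]
The $D_\nu^\pm$ are differential operators in $t$. Their coefficients are smooth for $y$ near $\cC$, and we extend them to $J$ with a cutoff.
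The expansion is uniform, and may be differentiated in $t$.

\vspace{1ex}
{\em The amplitude.}
We seek $b\sim1+\sum_{\nu\ge1}k^{-\nu}b_\nu(t,y)$ and $\tilde\beta\sim\sum_{\nu\ge1}k^{-\nu}\beta_\nu(y)$, both complex, such that
$B_+b=e^{2\pi i\tilde\beta}B_-b$ as formal series for $y\in\cC$. At order $k^{-\nu}$ this reads
\[
 b_\nu(t)-b_\nu(t-y)=2\pi i\beta_\nu+f_\nu(t,y),
\]
where $f_\nu$ is smooth and is determined by the earlier terms. Choose $\beta_\nu(y)$ so that the right side has mean zero. Let $\chi$ be smooth,
equal to 0 on $[0,\frac12]$ and to 1 on $[1,\infty)$. In terms of the Fourier coefficients of $f_\nu$, put
\[
 b_\nu(t,y)=\sum_{l\neq0}\chi\big(l^2|1-e^{-ily}|/c_0\big)\,\frac{\hat f_\nu(l,y)}{1-e^{-ily}}\;e^{ilt}.
\]
Each derivative costs only a power of $l$, so $b_\nu$ is smooth on $\T\times J$. By (F1) it solves the equation for $y\in\cC$.
Borel's lemma gives $b$ and $\tilde\beta$, smooth in $(t,y,1/k)$, with these expansions. Define $\beta={\rm Re}\,\tilde\beta$.

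\vspace{1ex}
{\em The boundary condition.}
Now take $(k,y)=(k_p,y_p)$. By (\ref{eq:ebk}) and the choice of $q_0$, we have $\pm\zeta e^{-2\pi i\beta}=-1$. So (\ref{eq:full}) becomes
\[
 {\cal B}u=\kappa\,F\,(1+O(1/k))+O(k^{-\infty}),\qquad \kappa=1-e^{2\pi\,{\rm Im}\,\tilde\beta}\in\R .
\]
In (\ref{eq:lead}), the bracket which does not correspond to ${\cal B}u$ equals $2+O(1/k)$. Take $\gamma=0$ in the Dirichlet case, and note that
$\sin\vt\,|F|^2ds=dt$. In both cases Green's identity gives
\[
 0={\rm Im}\oint_\Gamma\overline u\,(\partial_nu+\gamma u)\,ds=-4\pi k\kappa\,(1+O(1/k))+O(k^{-\infty}).
\]
Hence $\kappa=O(k^{-\infty})$, and ${\cal B}u$ is $O(k^{-\infty})$ with all its derivatives. After subtracting from $u$ a smooth function which is
$O(k^{-\infty})$ in $C^2(\overline\Omega)$, the boundary condition holds exactly. We let $u_p$ be the result, divided by its norm.

\vspace{1ex}
{\em Normalization.}
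Let $r_n=\br\cdot\mathbf{n}$, with $\mathbf{n}$ the outward normal. Barnett's equal-energy identity \cite[Appendix~A]{barnett} holds for
Helmholtz solutions with no boundary condition imposed. Applied in the plane to $u$ and $\overline u$, it reads
\[
 2k^2\int_\Omega|u|^2=\oint_\Gamma r_n\big(k^2|u|^2-|\nabla u|^2\big)+2\,{\rm Re}\big((\br\cdot\nabla\overline u)\,\partial_nu\big)\;ds .
\]
By (\ref{eq:lead}) and $dW/ds=\cos\vt$, the integrand is $4k^2r_n|F|^2\sin^2\vt+O(k)$ for either boundary condition.
For $y\in\cC$ the law of reflection gives $2r_n\sin\vt=\bX(t)\cdot(\bfe(t-y)-\bfe(t))$. Therefore
\be
 \int_\Omega|u|^2=\int_\T(\bX(t+y)-\bX(t))\cdot\bfe(t)\,dt+O(1/k)=2\pi\ell(y)+O(1/k).
\label{eq:norm}
\ee
The norm is bounded above and below, and (a) follows.

\vspace{1ex}
{\em Concentration.}
Let $y_p\to y$. On compact subsets of $\Omega$ disjoint from the limiting caustic, all stationary points of (\ref{eq:u}) are nondegenerate.
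By (\ref{eq:hess}), each contributes a wave with direction $\bfe(t)$ and limiting intensity $|w-\tau\theta_t|^{-1}$. Distinct stationary
points have distinct directions. This intensity is the reciprocal of the Jacobian of $(t,\tau)\mapsto\br$. So away from the caustic the
semiclassical measure of $u$ is $dt\,d\tau$ on $\Lambda_y^+$. Its total mass is $2\pi\ell(y)$, and by (\ref{eq:norm}) no mass is left for
the caustic or the boundary. This proves (b).

Finally take $\br=\bc(t)$. A point of a strictly convex curve lies on just one of its tangents, so $t$ is the only stationary point. There
$\Phi_t=\Phi_{tt}=0$, and differentiating $\Phi_{tt}(\bc(t),t)=0$ gives $\Phi_{ttt}=\theta_t^2\,\bc_t\cdot\bfe$, which is bounded away from zero
by (F2). Stationary phase at a cubic critical point gives $|u(\bc(t))|\ge ck^{1/2-1/3}$ for large $k$. This proves (c).
\qed

\end{document}
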